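\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Claw}{\mathrm{CLAW}}

\title{Linear Space Is Necessary for Query-Optimal Quantum Claw Finding in Unbalanced Lists, and a General Quantum Time-Space Tradeoff for Boolean Matrix Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Most quantum time-space tradeoff lower bounds come from direct product theorems. That route requires many outputs, and for Boolean matrix multiplication it has also required the algorithm to fix its output schedule in advance. We give one result past each of these limits. Both hold for arbitrary quantum algorithms.

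The first concerns \emph{claw finding}: decide whether two lists of lengths $m$ and $n\ge m^2$ share a value. Storing the short list and running Grover search on the long one takes the optimal $O(\sqrt n)$ queries. This is the core of the Brassard--H{\o}yer--Tapp collision algorithm.
\begin{itemize}
\item We prove that the table cannot be avoided. Every algorithm making $O(\sqrt n)$ queries needs $\Omega(m)$ qubits, even on average over its steps, which is optimal up to a logarithmic factor. With $S\le m$ qubits, $\Omega(\sqrt n\,(m/S)^{1/6})$ queries are needed.
\item The space bound also holds for random inputs, where the problem is multi-target preimage search. For $N^{1/3}$ targets in a range of size $N$ it is $\Omega(N^{1/3})$, where recent work on collision finding gives $\Omega(N^{1/6})$.
\end{itemize}
The second concerns the Boolean product of $n\times n$ matrices.
\begin{itemize}
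\item We prove that space $S$ forces $\Omega(n^{2.5}/S^{1/4})$ queries under every output schedule. Beame, Kornerup, and Whitmeyer proved this for output-oblivious algorithms and left the general case open.
\item The bound holds for inputs with $O(n^2)$ nonzero elementary products, and on those inputs it is optimal up to logarithmic factors.
\end{itemize}
The conjectured tradeoff $T^2S=\widetilde\Omega(N)$ for unrestricted collision finding remains open.
\end{abstract}

\section{Introduction}

Several of the best known quantum speedups use a great deal of memory. A time-space tradeoff lower bound shows that this is necessary, by bounding the number of queries $T$ of every algorithm that keeps at most $S$ qubits. Classical bits count towards $S$ throughout.

\paragraph{Direct product theorems and tradeoffs for long outputs}
The standard method is due to Borodin and Cook~\cite{BC82}. One cuts the computation into segments and shows that a segment has only an exponentially small chance of producing many correct outputs. That small chance pays for guessing the memory at the start of the segment. Klauck, \v{S}palek, and de Wolf~\cite{KSW07} made the method quantum using a strong direct product theorem for OR. For Boolean matrix multiplication they obtained $T=\Omega(n^{2.5}/S^{1/2})$, which Beame, Kornerup, and Whitmeyer~\cite{BKW24} improved to $\Omega(n^{2.5}/S^{1/4})$.

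Both proofs choose the hard input after seeing which outputs a segment produces. They therefore apply only to \emph{output-oblivious} algorithms, whose output schedule is independent of the input. Beame, Kornerup, and Whitmeyer~\cite{BKW26} introduced \emph{selective} direct product theorems, in which the algorithm chooses the instances that it answers, as a tool for removing this restriction. They left sorting and Boolean matrix multiplication open, noting that each needs a single input distribution that is hard for all schedules. Since then, Ben-David and Ebtehaj~\cite{BE26} have proved direct product theorems for search problems, and Beame, Holman, and Kornerup~\cite{BHK26} have used the noise operator to prove a general tradeoff for sorting.

\paragraph{Tradeoffs for short outputs}
Counting outputs is of no use when the answer fits in memory. The central example is finding a collision in a random function with range size $N$, posed as an open problem by Aaronson~\cite{Aar21}. The algorithm of Brassard, H{\o}yer, and Tapp (BHT)~\cite{BHT98} stores $N^{1/3}$ values and searches for another input that hits one of them. Its $O(N^{1/3})$ queries are optimal, and its space is conjectured to be necessary.

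Hao, Huang, and Liu~\cite{HHL26} and Gao, Ji, and Xie~\cite{GJX26} proved tradeoffs for short-output problems designed for the purpose. Magniez and Zur~\cite{MZ26} proved the conjectured collision tradeoff for label-symmetric algorithms. For general algorithms, Ding, Dong, Liu, Wu, Yang, and Zhandry~\cite{DDL26} bounded the probability of finding a collision by $O(T^{5/2}S/N)$. Thus a query-optimal algorithm needs $\Omega(N^{1/6})$ qubits, the square root of the size of the BHT table.

\paragraph{The space needed for claw finding}
We study the problem that the BHT table is used to solve.

\begin{definition}
The function $\Claw_{m,n}$ takes lists $f\in\Z_q^m$ and $g\in\Z_q^n$. Its value is $1$ iff $g_i=f_j$ for some $i$ and $j$. We call the entries of $f$ \emph{targets}.
\end{definition}

For $n\ge m^2$ its quantum query complexity is $\Theta(\sqrt n)$~\cite{BDH05,Tan09}. An algorithm with less than $m$ space can still re-read the targets in superposition, or keep sketches of them. We show that no such strategy replaces the table.

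\begin{theorem}\label{thm:claw}
Let $n\ge m^2$, $q\ge 10mn$, and $1\le S\le m$. Every quantum algorithm that computes $\Claw_{m,n}$ with error at most $1/3$, using $T$ queries and average space at most $S$, has
\[
T=\Omega\big(\sqrt n\,(m/S)^{1/6}\big).
\]
In particular, $T=O(\sqrt n)$ requires average space $\Omega(m)$.
\end{theorem}

\begin{remark}
The table algorithm uses $O(m\log q)$ qubits, so for $q=n^{O(1)}$ the last statement is tight up to a logarithmic factor. We know of no earlier tight space bound for general quantum algorithms solving a collision or claw problem. We do not obtain the whole tradeoff curve. Searching over groups of targets gives $T=\widetilde O(\sqrt n\,(m/S)^{1/2})$, and we expect $1/2$ to be the true exponent.
\end{remark}

The same proof applies to random inputs.

\begin{theorem}\label{thm:multi}
Let $1\le S\le m\le q$, and let $f\in\Z_q^m$ and $g\in\Z_q^n$ be uniformly random. A quantum algorithm with $T$ queries and average space at most $S$ outputs an $i$ with $g_i\in\{f_1,\dots,f_m\}$ with probability
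\[
O\big((T+m)^2\,S^{1/3}m^{2/3}/q\big).
\]
\end{theorem}

\begin{remark}
For $m\le q^{1/3}$, constant success with the optimal $O(\sqrt{q/m})$ queries therefore needs $S=\Omega(m)$. The collision bound of~\cite{DDL26} gives $S=\Omega(m^{5/4}/q^{1/4})$ here. That is $\Omega(\sqrt m)$ at $m=q^{1/3}$ and trivial for $m\le q^{1/5}$. On the other hand, their bound covers collisions with no prescribed set of targets, and it can be stronger than ours when $S$ is very small.
\end{remark}

\paragraph{Boolean matrix multiplication with any output schedule}
Let $w(A,B)$ be the number of triples $(i,l,j)$ with $A_{il}=B_{lj}=1$.

\begin{theorem}\label{thm:bmm}
There is a constant $c>0$ such that the following holds for $\log_2 n\le S\le cn^2$. Suppose that a quantum algorithm with space $S$ outputs the Boolean product of $n\times n$ matrices $A,B$ with probability at least $2^{-S}$ whenever $w(A,B)\le 72n^2$. Then it makes $\Omega(n^{2.5}/S^{1/4})$ queries, even if the order and timing of its outputs depend on the input.
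\end{theorem}

Proposition~\ref{prop:alg} gives a matching algorithm for these inputs.

\paragraph{Techniques}
Both proofs follow the multiplicative adversary method~\cite{Spa08} in tracking a norm that each query increases by a small factor. Both also use a noise operator, as in~\cite{BHK26}.

For claw finding, the noise overwrites each entry of $g$ by a random target with probability $\alpha$. The overlap between the original and noisy runs of a segment is a polynomial in $\alpha$, bounded on $[0,1]$. Its derivative at $0$ measures how well the segment detects one claw. A large derivative forces the polynomial to be exponentially large at some nearby \emph{complex} $\alpha$. This supplies an exponentially large quantity, which is what one needs in order to guess the memory, although the problem has one output bit.

The closest work is~\cite{DDL26}. Like them, we plant a value, treat the memory entering a segment as advice, and apply Markov's inequality to a truncated Taylor series. They remove the advice with a moment of order $S$, which has the effect of multiplying the length of the segment by $S$. With complex rates we need only one copy of the segment, so $S$ enters additively. This is what allows $S$ to be as large as a constant fraction of $m$.

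For matrix multiplication, we give one distribution that is hard for every set of outputs, and a selective direct product theorem for ORs that may overlap.

\paragraph{Organization}
Section~\ref{sec:prelim} defines the model and collects standard tools. Section~\ref{sec:claw} proves Theorems~\ref{thm:claw} and~\ref{thm:multi}. Section~\ref{sec:bmm} proves Theorem~\ref{thm:bmm} and the matching upper bound. Section~\ref{sec:disc} discusses what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Space-bounded quantum computation}

We call the coordinates of an input $x\in\Z_q^L$ \emph{cells}. A query is the unitary
\[
\calO_x\ket{c,a,w}=\omega^{a x_c}\ket{c,a,w},\qquad \omega=e^{2\pi\mathrm{i}/q}.
\]
An algorithm consists of $T$ layers. Each layer applies a query, with arbitrary input-independent quantum channels before and after it. It may measure, discard qubits, and write to a write-only output tape. Let $S_t$ be the number of qubits that layer $t$ passes on. The \emph{space} is $\max_t S_t$ and the \emph{average space} is $\frac1T\sum_t S_t$. In a matrix product, each output is a position together with its value. This includes the general model of~\cite{HM23,BKW26}.

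We purify all channels by keeping the discarded systems and never acting on them again. A \emph{segment} is a run of consecutive layers. It acts as an isometry $V(x)$ on the qubits that enter it. A \emph{$b$-query state} is a function
\[
\phi(x)=U_t\calO_x\cdots U_1\calO_xU_0\ket0,\qquad t\le b,
\]
where the $U$'s are fixed isometries. If a segment has at most $b$ layers, then $x\mapsto V(x)e$ is a $b$-query state for each fixed unit vector $e$.

A vector-valued function has \emph{degree at most $b$} if it is a sum of functions that each depend on at most $b$ cells. A query raises the degree by at most one. We write $\norm{\phi}_2^2=\E_x\norm{\phi(x)}^2$ for uniform $x$.

\subsection{The recording basis}

We use Zhandry's recording basis~\cite{Zha19}, in the form given in~\cite{HM23}. Enlarge the space $\C^q$ of each cell by a basis vector $\ket\bot$, and put
\[
\ket u=q^{-1/2}\sum_{y\in\Z_q}\ket y,\qquad
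\ket v=\ket\bot-\ket u,\qquad
F=I-\ket v\bra v .
\]
The reflection $F$ exchanges $\ket\bot$ and $\ket u$. The \emph{recording form} of a function $\phi$ is
\[
\tilde\phi=q^{-L/2}\sum_x\phi(x)\otimes F^{\otimes L}\ket x
=\sum_{z\in(\Z_q\cup\{\bot\})^L}\tilde\phi_z\otimes\ket z .
\]
We call $z$ a \emph{record}. Three properties follow directly from the definition:
\begin{itemize}
\item $\norm{\tilde\phi}=\norm\phi_2$.
\item Applying $\bra u$ to any one cell of $\tilde\phi$ gives zero.
\item If $\phi$ has degree at most $b$, then $\tilde\phi_z=0$ whenever $z$ has more than $b$ entries other than $\bot$.
\end{itemize}

\subsection{A derivative bound}

Markov's inequality~\cite{Che66} states that if a real polynomial of degree at most $k$ is bounded by $h$ in absolute value on an interval of length $\ell$, then its derivative is bounded there by $2k^2h/\ell$.

\begin{proposition}\label{prop:markov}
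Let $P$ be a complex polynomial, $K\ge1$, and $\delta>0$. If $|P(\alpha)|\le1$ for $\alpha\in[0,\delta]$ and $|P(\alpha)|\le2^K$ for complex $|\alpha|\le\delta$, then $|\operatorname{Re}P'(0)|\le32K^2/\delta$.
\end{proposition}

\begin{proof}
By Cauchy's estimate, the coefficient of $\alpha^t$ has modulus at most $2^K\delta^{-t}$. Truncating $P$ at degree $k=\lceil K\rceil\le2K$ therefore changes it by at most $2^{K-k}\le1$ on $[0,\delta/2]$, and does not change $P'(0)$. Apply Markov's inequality to the real part of the truncation, with $h=2$ and $\ell=\delta/2$.
\end{proof}

\section{Space lower bounds for claw finding}\label{sec:claw}

Throughout this section, $x=(f,g)$ is uniform in $\Z_q^m\times\Z_q^n$ and $q\ge m$. Let $x^{ij}$ be $x$ with $g_i$ overwritten by $f_j$. If $\Psi(x)$ is the purified final state of an algorithm, define its \emph{response} to be
\[
R=\sum_{i=1}^n\E_{x,j}\norm{\Psi(x^{ij})-\Psi(x)}^2,
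\]
where $j$ is uniform in $[m]$. The hybrid argument for search~\cite{BBBV97} gives $R\le4T^2$. Both theorems follow from an improvement of this bound when $S\ll m$.

\begin{theorem}\label{thm:response}
If the algorithm makes $T$ queries and has average space at most $S$, where $1\le S\le m$, then $R=O\big((T+m)^2(S/m)^{1/3}\big)$.
\end{theorem}

Define the following operators on functions of $x$, for $\alpha\in\C$:
\[
(C_{ij}\phi)(x)=\phi(x^{ij}),\qquad
C_i=\frac1m\sum_{j=1}^mC_{ij},\qquad
N_\alpha=\prod_{i=1}^n\big(I+\alpha(C_i-I)\big).
\]
The $C_i$ are commuting idempotents and do not increase degree. For $\alpha\in[0,1]$, the operator $N_\alpha$ averages over inputs in which each entry of $g$ is independently overwritten by a random target with probability $\alpha$.

The proof has three parts.
\begin{description}
\item[(i)] The $L^2$ operator norm of $C_i$ grows with $q$, because claws are rare. We construct a larger norm in which $C_i$ is bounded and queries are almost isometries.
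\item[(ii)] We use that norm to bound $N_\alpha\phi$ for complex $\alpha$, when $\phi$ is produced from a fixed initial state.
\item[(iii)] We allow the initial state to depend on the input, and deduce a bound on the response of one segment.
\end{description}

\subsection{Part (i): A norm that weights collisions}

Set $\lambda=q/m\ge1$. For a record $z$, let $\nu_y(z)$ be the number of cells, in both lists together, that hold $y$. Define
\[
W(z)=\prod_{y:\ \nu_y(z)\ge1}\lambda^{\nu_y(z)-1}\,\nu_y(z)!\,,
\qquad
\Big\|\sum_z\xi_z\otimes\ket z\Big\|_W^2=\sum_zW(z)\norm{\xi_z}^2 .
\]
Write $\norm\phi_W=\norm{\tilde\phi}_W$. Since $W\ge1$, we have $\norm\phi_2\le\norm\phi_W$, with equality for constant functions.

Suppose that all cells but one are fixed, and that $y$ occurs $\nu_y$ times among them. Changing the remaining cell from $\bot$ to $y$ multiplies $W$ by
\begin{equation}\label{eq:kappa}
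\kappa_y=\begin{cases}1&\text{if }\nu_y=0,\\ \lambda(\nu_y+1)&\text{if }\nu_y\ge1.\end{cases}
\end{equation}
Let $\Delta$ be the diagonal matrix on that cell with $\Delta\ket\bot=\ket\bot$ and $\Delta\ket y=\sqrt{\kappa_y}\ket y$. If $\sum_y\nu_y\le b\le m$, then $\frac1q\sum_{y:\,\nu_y\ge1}\kappa_y\le2b/m$, and so
\begin{equation}\label{eq:v}
\norm{\Delta\ket v-\ket v}^2\le 2b/m,\qquad \norm{\Delta\ket v}^2\le2+2b/m\le4 .
\end{equation}

Let $\calO_{c,a}$ denote multiplication by $\omega^{ax_c}$.

\begin{lemma}\label{lem:query}
If $\phi$ has degree at most $b\le m$, then $\norm{\calO_{c,a}\phi}_W\le e^{8\sqrt{b/m}}\norm\phi_W$.
\end{lemma}

\begin{proof}
In recording form, $\calO_{c,a}$ acts on cell $c$ as $FZF$, where $Z$ is a diagonal unitary. It preserves the contents of all other cells, so we may fix those contents. At most $b$ of them differ from $\bot$. In this block, $Z$ is an isometry for the weighted norm, and the weighted norm of $F$ is $\norm{\Delta F\Delta^{-1}}$. We have
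\[
F-\Delta F\Delta^{-1}=(\Delta-I)\ket v\bra v\Delta^{-1}-\ket v\bra v(\Delta-I)\Delta^{-1}.
\]
Since $\norm{\ket v}=\sqrt2$ and $\norm{\Delta^{-1}}\le1$, each term has norm at most $2\sqrt{b/m}$ by~\eqref{eq:v}. Hence $FZF$ has weighted norm at most $(1+4\sqrt{b/m})^2$.
\end{proof}

\begin{lemma}\label{lem:copy}
If $\phi$ has degree at most $b\le m$, then $\norm{C_i\phi}_W\le5\norm\phi_W$.
\end{lemma}

\begin{proof}
Write operators on the cells $(g_i,f_j)$ in that order. In the standard basis,
\[
C_{ij}=\sqrt q\sum_y\ket u\bra y\otimes\ket y\bra y .
\]
We have $F\ket u=\ket\bot$ and $F\ket y=\ket y+q^{-1/2}\ket v$. On vectors orthogonal to $\ket u$, we also have $\bra yF=\bra y+q^{-1/2}\bra\bot$ and $\sum_yF\ket y\bra yF=I$. So on $\tilde\phi$, the operator $C_{ij}$ acts as
\[
\ket\bot\bra\bot\otimes I+\sum_y\ket\bot\bra y\otimes
\Big(\ket y\bra\bot+\sqrt q\,\ket y\bra y+\ket v\bra y+q^{-1/2}\ket v\bra\bot\Big).
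\]
The last term sums to $\ket\bot\bra u\otimes\ket v\bra\bot$, which annihilates $\tilde\phi$. The remaining terms are
\[
K^0=\ket\bot\bra\bot\otimes I,\quad
K^1_j=\sum_y\ket{\bot,y}\bra{y,\bot},\quad
K^2_j=\sqrt q\sum_y\ket{\bot,y}\bra{y,y},\quad
K^3_j=\sum_y\ket{\bot,v}\bra{y,y}.
\]
The first is a diagonal projection. The second moves a value between two cells, which preserves $W$. Both have weighted norm at most $1$.

For the other two, let $E_j$ be the set of records whose cells $g_i$ and $f_j$ hold the same value in $\Z_q$. For $z\in E_j$, let $\nu(z)\ge2$ be the multiplicity of that value. By~\eqref{eq:kappa}, erasing cell $g_i$ divides $W(z)$ by $\lambda\nu(z)$. Put
\[
h_j=\sum_{z\in E_j}\frac{q\,W(z)}{\lambda\nu(z)}\norm{\tilde\phi_z}^2 .
\]
Since $K^2_j$ maps distinct records of $E_j$ to multiples of distinct records, $\norm{K^2_j\tilde\phi}_W^2=h_j$. Next, let $z'$ range over the contents of the other cells. By~\eqref{eq:v} and Cauchy--Schwarz,
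\begin{align*}
\norm{K^3_j\tilde\phi}_W^2
&\le4\sum_{z'}W(\bot,\bot,z')\Big\|\sum_y\tilde\phi_{(y,y,z')}\Big\|^2\\
&\le4q\sum_{z',y}W(\bot,y,z')\norm{\tilde\phi_{(y,y,z')}}^2=4h_j .
\end{align*}
A record $z$ belongs to fewer than $\nu(z)$ of the sets $E_j$, and $q/\lambda=m$. Therefore $\frac1m\sum_jh_j\le\norm\phi_W^2$. By convexity, the averages over $j$ of $K^2_j\tilde\phi$ and $K^3_j\tilde\phi$ have weighted norms at most $\norm\phi_W$ and $2\norm\phi_W$. Adding the four bounds proves the lemma.
\end{proof}

\subsection{Part (ii): Planting targets at a complex rate}

A query involves only one cell. So only one of the $n$ factors of $N_\alpha$ can fail to commute with it, and the next bound is independent of $n$.

\begin{lemma}\label{lem:complex}
Let $\phi$ be a $b$-query state with $b\le m$. For every complex $\alpha$ with $|\alpha|\le1/2$,
\[
\norm{N_\alpha\phi}_2\le\exp\Big(8\sqrt{b^3/m}+18\,b\,|\alpha|\Big).
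\]
\end{lemma}

\begin{proof}
Let $M_i=I+\alpha(C_i-I)$. Since $C_i$ is idempotent, $M_i^{-1}=I-\frac{\alpha}{1-\alpha}(C_i-I)$. Both operators preserve the functions of degree at most $b$. On those functions, Lemma~\ref{lem:copy} bounds their weighted norms by $1+6|\alpha|$ and $1+12|\alpha|$.

The operator $C_i$ commutes with multiplication by any function that does not depend on $g_i$. Hence
\[
N_\alpha\calO_{c,a}=
\begin{cases}
\calO_{c,a}N_\alpha&\text{if $c$ is a cell of $f$,}\\
M_i\,\calO_{c,a}\,M_i^{-1}N_\alpha&\text{if $c$ is the cell $g_i$.}
\end{cases}
\]

Let $\phi_t$ be the state after $t$ queries, and track $\norm{N_\alpha\phi_t}_W$. Initially it is $1$, because $\phi_0$ is a constant unit vector. Input-independent isometries do not change it. A query applies some $\calO_{c,a}$ to each workspace basis component, and the squared weighted norm is the sum over those components. By the identity above and Lemma~\ref{lem:query}, each query therefore multiplies the tracked norm by at most
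\[
(1+6|\alpha|)\,e^{8\sqrt{b/m}}\,(1+12|\alpha|)\le e^{8\sqrt{b/m}+18|\alpha|}.
\]
There are at most $b$ queries, and $\norm{\cdot}_2\le\norm{\cdot}_W$.
\end{proof}

\subsection{Part (iii): The response of one segment}

\begin{lemma}\label{lem:segment}
Let $V$ be a segment with at most $b\le m$ queries and $\sigma$ incoming qubits. For each $x$, let $\psi(x)$ be an arbitrary pure state of those qubits and an auxiliary system on which $V$ does not act. If $\max\{1,\sqrt{b^3/m}\}\le s\le b$, then
\[
\sum_{i=1}^n\E_{x,j}\big\|\big(V(x^{ij})-V(x)\big)\psi(x)\big\|^2=O\big((\sigma+s)^2\,b/s\big).
\]
\end{lemma}

\begin{proof}
Define the polynomial
\[
P(\alpha)=\E_x\ \psi(x)^\dagger\,V(x)^\dagger\,(N_\alpha V)(x)\,\psi(x).
\]
Here $N_\alpha$ acts on $V$ alone. Since $V(x)$ and $V(x^{ij})$ are isometries and $\frac{d}{d\alpha}N_\alpha|_{\alpha=0}=\sum_i(C_i-I)$, the sum in the statement equals $-2\operatorname{Re}P'(0)$.

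For $\alpha\in[0,1]$, the operator $(N_\alpha V)(x)$ is an average of isometries, so $|P(\alpha)|\le1$.

Now let $|\alpha|\le\delta:=s/(2b)$, and let $e$ range over an orthonormal basis of the incoming space. The operator norm is at most the Frobenius norm, so Lemma~\ref{lem:complex} gives
\[
|P(\alpha)|\le\E_x\norm{(N_\alpha V)(x)}
\le\Big(\sum_e\norm{N_\alpha(Ve)}_2^2\Big)^{1/2}
\le2^{\sigma/2}e^{17s}\le2^{\sigma+25s}.
\]
Proposition~\ref{prop:markov} with $K=\sigma+25s$ completes the proof.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:response}]
Cut the algorithm into segments $V_1,\dots,V_r$, and let $\psi_k(x)$ be the purified state entering $V_k$. For any inputs $x$ and $x'$,
\[
\Psi(x')-\Psi(x)=\sum_{k=1}^rV_r(x')\cdots V_{k+1}(x')\big(V_k(x')-V_k(x)\big)\psi_k(x).
\]
The triangle inequality gives
\begin{equation}\label{eq:hybrid}
\sqrt R\le\sum_{k=1}^r\Big(\sum_i\E_{x,j}\big\|\big(V_k(x^{ij})-V_k(x)\big)\psi_k(x)\big\|^2\Big)^{1/2}.
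\end{equation}
If each segment is a single layer, then the $i$th term of the inner sum is at most four times the probability that the layer queries $g_i$. Thus $R\le4T^2$, which proves the theorem when $S>m/64$.

Assume that $S\le m/64$, and put
\[
\ell=\lceil(S^2m)^{1/3}\rceil,\qquad b=2\ell,\qquad s=8S .
\]
We have $4S\le(S^2m)^{1/3}\le m/16$ and $b\le4(S^2m)^{1/3}$. Hence $\sqrt{b^3/m}\le s\le b\le m$.

Divide the layers into consecutive blocks of length $\ell$. In each complete block, cut after the layer with the smallest $S_t$. This gives at most $T/\ell+1$ segments, each with at most $b$ layers. Their numbers of incoming qubits satisfy $\sum_k\sigma_k\le\frac1\ell\sum_tS_t\le ST/\ell$. By~\eqref{eq:hybrid} and Lemma~\ref{lem:segment},
\[
\sqrt R=O\Big(\sqrt{b/s}\,\sum_k(\sigma_k+s)\Big)=O\big((T+\ell)\sqrt{S/\ell}\big).
\]
Finally, $\ell\le m$ and $S/\ell\le(S/m)^{1/3}$.
\end{proof}

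\begin{proof}[Proof of Theorem~\ref{thm:claw}]
A uniform $x$ has a claw with probability at most $mn/q\le1/10$, so it is accepted with probability at most $2/5$. Every $x^{ij}$ has a claw and is accepted with probability at least $2/3$. The acceptance probabilities of two unit vectors differ by at most their distance. Therefore, for uniform $i$,
\[
\E_{x,i,j}\norm{\Psi(x^{ij})-\Psi(x)}\ge1/4,
\]
and $R\ge n/16$. Since $R\le4T^2$, we have $T\ge\sqrt n/8\ge m/8$. Theorem~\ref{thm:response} now gives $n=O(T^2(S/m)^{1/3})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Let $\Pi_i$ project onto the output $i$. The event $g_i=f_j$ has probability $1/q$, and conditioned on it the input is distributed as $x^{ij}$. The success probability is therefore at most
\[
\frac1q\sum_{i,j}\E_x\norm{\Pi_i\Psi(x^{ij})}^2
\le\frac{2m}{q}\Big(\sum_i\E_x\norm{\Pi_i\Psi(x)}^2+R\Big)
\le\frac{2m}{q}(1+R).
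\]
Apply Theorem~\ref{thm:response}.
\end{proof}

\begin{remark}
Both theorems still hold if the algorithm starts with $S$ qubits that depend arbitrarily on $f$. The inputs $x$ and $x^{ij}$ have the same $f$, so~\eqref{eq:hybrid} is unchanged, and $\sum_k\sigma_k$ grows only by $S$. Thus unlimited preprocessing of the targets does not remove the need for linear space.
\end{remark}

\section{A general tradeoff for Boolean matrix multiplication}\label{sec:bmm}

We count only the outputs equal to $0$, since one nonzero input entry can reveal many outputs equal to $1$. We first show that it is hard to name a large all-zero set in a sparse random string. We then give a distribution under which any $k^2$ zero outputs name such a set.

\subsection{A selective direct product theorem for overlapping ORs}

The following lemma plays the role of the selective theorem for OR in~\cite{BKW26}. It requires no partition of the input into instances.

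\begin{lemma}\label{lem:zeros}
Let the bits of $x\in\{0,1\}^L$ be independent, each equal to $1$ with probability $p$. Suppose that an algorithm makes $b$ queries and outputs a set $U\subseteq[L]$. The probability that $|U|\ge t$ and $x$ is zero on $U$ is at most $\exp(4b\sqrt p-3pt/4)$.
\end{lemma}

\begin{proof}
Purify each input bit as $\ket\mu=\sqrt{1-p}\ket0+\sqrt p\ket1$. Let $G=2I-\ket\mu\bra\mu$, and let $\mathbf G=G^{\otimes L}$ act on the input register. The operator $\mathbf G^{-2}$ is the noise operator with correlation $1/4$.

For each workspace basis state, a query acts as the identity or as $Z=\mathrm{diag}(1,-1)$ on one input bit. In an orthonormal basis containing $\ket\mu$, the off-diagonal entries of $Z$ have modulus $2\sqrt{p(1-p)}$. Conjugation by $G$ doubles one of them and halves the other. Hence $\norm{GZG^{-1}}\le1+2\sqrt p$. The initial state is fixed by $\mathbf G$, and workspace operations commute with $\mathbf G$. So the final joint state $\psi$ has $\norm{\mathbf G\psi}\le e^{2b\sqrt p}$.

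Let $\Pi_U$ project onto the inputs that vanish on $U$. Since $\norm{\bra0G^{-1}}^2=1-3p/4$ and $\norm{G^{-1}}=1$, we have $\norm{\Pi_U\mathbf G^{-1}}^2\le e^{-3p|U|/4}$. The success projector $\Pi$ is a direct sum over workspace basis states, with each block either zero or a $\Pi_U$ with $|U|\ge t$. Therefore
\[
\norm{\Pi\psi}^2\le\norm{\Pi\mathbf G^{-1}}^2\norm{\mathbf G\psi}^2\le e^{-3pt/4}e^{4b\sqrt p}.\qedhere
\]
\end{proof}

\subsection{One distribution for all sets of outputs}

Let $r=\lfloor n/2\rfloor$. We use a standard random construction of an expander.

\begin{proposition}\label{prop:expander}
For every integer $d\ge8$ there are sets $P_1,\dots,P_n\subseteq[r]$ of size at most $d$ such that any $s\le r/(64d)$ of them have a union of size at least $sd/2$.
\end{proposition}

\begin{proof}
Form each set from $d$ independent uniform draws. Fix $s$ sets and put $\beta=4sd/r\le1/16$. Each of their $sd$ draws repeats an earlier one with conditional probability at most $sd/r$. So at least half are repeats with probability at most $2^{sd}(sd/r)^{sd/2}=\beta^{sd/2}$.

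Since $n\le3r$, there are at most $(en/s)^s\le(12ed/\beta)^s$ choices of the sets. The total failure probability is at most $\sum_{s\ge1}(12ed\cdot16^{1-d/2})^s\le\sum_{s\ge1}10^{-s}<1$.
\end{proof}

Let $P\in\{0,1\}^{n\times r}$ have these sets as its rows. Let $X,Y\in\{0,1\}^{n\times r}$ have independent entries, each equal to $1$ with probability $1/d$. Our input is
\[
A=\begin{bmatrix}X&P\end{bmatrix},\qquad
B=\begin{bmatrix}P^{\mathsf T}\\Y^{\mathsf T}\end{bmatrix},
\]
with a zero column and row appended if $n$ is odd. Entry $(i,j)$ of the Boolean product is
\begin{equation}\label{eq:entry}
\bigvee_{l\in P_j}X_{il}\ \vee\ \bigvee_{l\in P_i}Y_{jl}.
\end{equation}
For a set $E$ of positions, let $U(E)$ be the set of entries of $X$ and $Y$ that occur in~\eqref{eq:entry} for some $(i,j)\in E$.

The next proof charges each output to its row or to its column. The coloring argument of~\cite{BKW24} also uses both directions, but builds a new input for each $E$. Here the expansion of $P$ serves all $E$ at once.

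\begin{lemma}\label{lem:cover}
If $k\le r/(64d)$ and $|E|=k^2$, then $|U(E)|\ge k^2d/2$.
\end{lemma}

\begin{proof}
Call a row \emph{light} if it contains at most $k$ positions of $E$. By Proposition~\ref{prop:expander}, a light row $i$ containing $s$ positions contributes at least $sd/2$ entries of row $i$ of $X$.

Fewer than $k$ rows are not light. So the remaining positions of $E$ number fewer than $k$ in each column. A column $j$ containing $s$ of them contributes at least $sd/2$ entries of row $j$ of $Y$. All these contributions are disjoint.
\end{proof}

\subsection{Proof of the tradeoff}

\begin{proof}[Proof of Theorem~\ref{thm:bmm}]
Put
\[
k=\lceil5\sqrt S\rceil,\qquad d=\lfloor r/(64k)\rfloor,\qquad b=\lfloor k^2\sqrt d/32\rfloor .
\]
For small enough $c$ we have $S\ge2$, $d\ge8$, and $b\ge1$. Use the distribution above. A query to $(A,B)$ can be simulated with one query to $(X,Y)$.

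Each entry of the product is zero with probability at least $(1-1/d)^{2d}\ge1/9$. So with probability at least $1/18$, the product has at least $n^2/18$ zeros. Also $\E\,w(A,B)\le2n^2$, so $w(A,B)>72n^2$ has probability at most $1/36$. It follows that, with probability at least $2^{-S}/36$, the algorithm is correct and outputs at least $n^2/18$ zeros.

Cut the algorithm into $\lceil T/b\rceil$ segments of at most $b$ queries. Call a segment \emph{productive} if it outputs the value $0$ for at least $k^2$ distinct positions and is correct on the set $E$ of the first $k^2$ of them. In that case $(X,Y)$ vanishes on $U(E)$. By Lemmas~\ref{lem:zeros} and~\ref{lem:cover}, a segment started in the maximally mixed state is productive with probability at most
\[
\exp\big(4b/\sqrt d-3k^2/8\big)\le e^{-k^2/4}.
\]
Every state on at most $S$ qubits is at most $2^S$ times the maximally mixed state in the semidefinite order (cf.~\cite{Aar05}). So in the actual run, the probability is at most $2^Se^{-k^2/4}$.

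Suppose that $\lceil T/b\rceil\le n^2/(18k^2)$. Then every correct run with at least $n^2/18$ zeros has a productive segment. There are at most $n^2\le4^S$ segments, so
\[
2^{-S}/36\le8^Se^{-25S/4}.
\]
This is false for $S\ge2$. Hence $\lceil T/b\rceil>n^2/(18k^2)\ge2$, and
\[
T=\Omega(n^2b/k^2)=\Omega(n^2\sqrt d)=\Omega(n^{2.5}/S^{1/4}).\qedhere
\]
\end{proof}

\subsection{A matching algorithm}

As in the output-sensitive algorithm of Jeffery, Kothari, Le Gall, and Magniez~\cite{JKLM16}, we search over the middle index.

\begin{proposition}\label{prop:alg}
For $1\le S\le n^2$, the Boolean product of matrices with $w(A,B)=O(n^2)$ can be computed with bounded error using $\widetilde O(n^{2.5}/S^{1/4})$ queries and $O(S)+\mathrm{polylog}(n)$ qubits.
\end{proposition}

\begin{proof}
Grover search with doubling and binary search finds the next marked item in a list with $\widetilde O(\sqrt h)$ tests, where $h$ is the distance to that item or to the end. So $t$ marked items among $L\le n$ can be listed with $\widetilde O(\sqrt{L(t+1)})$ tests, polylogarithmic space, and inverse polynomial error.

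Let $k=\lfloor\sqrt S\rfloor$. Process the output in tiles $I\times J$ of side at most $k$, keeping one tile in memory. For each $l$, let $a_l$ be the number of $i\in I$ with $A_{il}=1$ and $b_l$ the number of $j\in J$ with $B_{lj}=1$. Put $w_{IJ}=\sum_la_lb_l$.

Testing whether $a_lb_l>0$ takes $\widetilde O(\sqrt k)$ queries, and at most $w_{IJ}$ indices pass. So we can list these indices with $\widetilde O(\sqrt{kn(w_{IJ}+1)})$ queries. As each $l$ is found, list its nonzero entries with $\widetilde O(\sqrt{ka_lb_l})$ queries and update the tile. By Cauchy--Schwarz, the updates cost $\widetilde O(\sqrt{knw_{IJ}})$ in total.

There are $O(n^2/k^2)$ tiles, and the $w_{IJ}$ sum to $O(n^2)$. A second application of Cauchy--Schwarz gives $\widetilde O(n^{2.5}/\sqrt k)$ queries.
\end{proof}

\section{Discussion}\label{sec:disc}

We have determined, up to a logarithmic factor, the space needed for query-optimal claw finding when $n\ge m^2$. We have also removed the output-oblivious restriction from the tradeoff for Boolean matrix multiplication.

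The most important question left open is collision finding without a prescribed set of targets. Theorem~\ref{thm:multi} shows that an $O(N^{1/3})$-query algorithm needs $\Omega(N^{1/3})$ qubits if, like BHT, it finds a collision with one endpoint in a fixed set of $O(N^{1/3})$ inputs. A quantum walk holds its set in superposition and changes it over time. Our operator $N_\alpha$ plants values from a fixed list, and it gives no new bound for balanced claw finding or element distinctness. Within the unbalanced case, it remains to raise the exponent $1/6$ in Theorem~\ref{thm:claw} to $1/2$.

For Boolean matrix multiplication, we do not know whether $\widetilde O(n^{2.5}/S^{1/4})$ queries suffice without a bound on $w(A,B)$. The algorithm would have to test whether a middle index contributes an output that is not already known to be $1$. That test is an instance of graph collision.

\end{document}
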